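# Nonlinear Skorokhod equations are well posed: entropy solutions on Wiener space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\Delta u+b(u)+\sigma(u)\diamond\dot W$, where $\sigma$ is nonlinear, the product is a Skorokhod integral, and the Gaussian noise need not be white in time. We treat the equation as a scalar conservation law on Wiener space. We prove global existence, uniqueness and stability of entropy solutions for arbitrary integrable, possibly anticipating, initial data. The result covers ordinary equations driven by fractional Brownian motion with any Hurst index $H\in(0,1)$, and heat equations with space-only or fractional space-time noise. We also construct a canonical global solution for planar white noise. An example shows that Malliavin differentiable solutions need not exist globally, and that uniqueness fails without an entropy condition.

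## 1. Introduction

Lototsky and Rozovskii [LR] used the Skorokhod integral to treat time-only, space-only and space-time noise in one framework that preserves the mean dynamics. Their theory is linear, and its solutions are generalized random elements. We solve the nonlinear problem
$$
\partial_tu=\Delta u+b(u)+\sigma(u)\diamond\dot W,\qquad u(0)=u_0,\qquad x\in\mathbb R^d,\tag{1}
$$
in the class of integrable random fields. The case $d=0$ is an ordinary stochastic differential equation. Outside the Itô setting, Picard iteration fails for (1), because each step loses a Malliavin derivative.

**Previous results.**

* For Brownian motion and a differentiable anticipating $u_0$, Buckdahn [Bu] obtained a unique solution up to a small random time, and a global one under additional conditions.
* For fractional Brownian motion with $H>1/2$, Hu [Hu2] viewed the equation as a first-order hyperbolic equation in infinitely many variables. He solved it by characteristics up to a small random time. Global results concern linear $\sigma$ [Hu2, JM, LSM].
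* For heat equations whose noise is not white in time, the Skorokhod theory concerns linear $\sigma$ [Hu1, HN, HHNT, LR]. This includes the global $L^1$ solutions of Quastel, Ramírez and Virág for planar white noise [QRV], and those of [LSWZ].
* Convergence of Wick-type Wong–Zakai approximations is known for linear $\sigma$ [HØ, LS, Sc].

**What is new.** Theorem 1 gives global well-posedness and Wong–Zakai convergence for nonlinear $\sigma$. To my knowledge, it is the first such result for fractional Brownian motion with any $H\ne1/2$, for Brownian motion with general anticipating data, and for heat equations with noise correlated in time. Theorem 4 treats a singular case, planar white noise. Proposition 5 shows that a weak notion of solution and a selection principle are both necessary.

The method is scalar. For $d\ge1$ it does not cover every noise for which the linear equation is solvable. For example, for $d=1$ and noise that is white in space, it requires a temporal Hurst index above $3/4$.

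**Method.** The operator $\delta$ is a divergence, so (1) is a conservation law in the sample variable. We borrow the $L^1$ contraction of Kruzhkov [Kr], the integral solutions of Bénilan [Be], Kuznetsov's comparison with viscous solutions [Ku], and the Doss–Sussmann transformation [Do, Su]. Entropy conditions adapted to noise appear, for conservation laws in physical space, in [LPS, KS].

There are two main new steps. One is a dimension-free $L^1$ bound on the trace of the Malliavin derivative (Section 4). The other is a coupling that makes the fine scales of the noise independent of an approximate solution (Section 5).

## 2. Setting and results

Fix $T>0$ and $d\ge0$. Write $P=\partial_t-\Delta$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. Let $p_t$ be the kernel of $e^{t\Delta}$, and let $\varrho=ce^{-\langle x\rangle}$ be a probability density. Then $\varrho(x+y)\le e^{|y|}\varrho(x)$ and $|\nabla\varrho|+|\Delta\varrho|\le C\varrho$. If $d=0$, omit $x,\nabla,\Delta$ and put $p_t=\varrho=1$.

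Let $W$ be an isonormal process on a separable Hilbert space $\mathcal H$, generating the $\sigma$-field of $\Omega$. Let $D$, $\delta$ and $N=\delta D$ be the Malliavin derivative, the Skorokhod integral and the number operator [Nu]. For $e\in\mathcal H$ we write $D_eF=\langle DF,e\rangle$, so that
$$\delta(Fe)=FW(e)-D_eF.$$

Let $L^p=L^p(\mathbb R^d\times\Omega,\varrho\,dx\,d\mathbb P)$ and $L^p_T=L^p(0,T;L^p)$, with norms $\|\cdot\|_p$ and $\|\cdot\|_{p,T}$.

**Coefficients.** Throughout, $b$ is $L$-Lipschitz, $\sigma\in C^2(\mathbb R)$, and for some $\theta\in[0,1]$,
$$
|\sigma(k)|\le L\langle k\rangle^{\theta},\qquad|\sigma'(k)|\le L,\qquad|\sigma''(k)|\le L\langle k\rangle^{-\theta}.
$$
The case $\theta=0$ is $\sigma\in C_b^2$. The case $\theta=1$ includes affine functions and $\sqrt{1+k^2}$.

**Noise.** Let $(\tau_q)_{q\in\mathbb R^{1+d}}$ be a strongly continuous orthogonal group on $\mathcal H$. Identify $Z\in\mathcal H$ with its orbit $Z(q)=\tau_qZ$, and put
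$$
h=(P+1)Z,\qquad X=W(Z),\qquad\dot W=W(h).
$$
Here $h$ is an $\mathcal H$-valued distribution. Thus $\dot W$ is a stationary Gaussian noise, and $X$ is the stationary solution of $(P+1)X=\dot W$. Set
$$
|Z|_*^2=|Z|^2+|\nabla Z|^2,\qquad K_Z(q)=\langle Z(0),h(q)\rangle=\mathbb E[X(0)\dot W(q)].
$$
We call $Z$ **admissible** if $|Z|_*<\infty$, the distributions $K_Z$ and $\nabla K_Z$ are locally integrable functions, and
$$
\nu_Z(\lambda):=\sup_q\int_0^T\!\!\int e^{-\lambda t+|x|}p_t(x)\,(|K_Z|+|\nabla K_Z|)((t,x)+q)\,dx\,dt\to0
$$
as $\lambda\to\infty$. We call $Z$ **smooth** if its orbit is $C^\infty$. A smooth $Z$ is admissible, and satisfies $K_Z(0)=|Z|_*^2$.

Let $\rho_a$ be the centered Gaussian density of variance $a$ on $\mathbb R^{1+d}$, and let $M_a=\int\rho_a(q)\tau_q\,dq$. The $M_a$ form a strongly continuous semigroup of injective self-adjoint contractions, and $M_ah$ is a bounded function. If $DV=M_aU$ for some $a>0$, we define $D_hV=\langle U,M_ah\rangle$.

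**Solutions.** A field $F=f(x,W(e_1),\dots,W(e_n))$, with $n\ge0$ and $f\in C_c^\infty(\mathbb R^{d+n})$, is **cylindrical**. It is **elementary** if all $e_i$ lie in $\bigcup_{a>0}M_a\mathcal H$. Elementary fields are dense in $L^1$.

A **solution** of (1) is a $u\in C([0,T];L^1)$ such that, for all elementary $F$ and all $t$,
$$
\mathbb E\!\int(u(t)-u_0)F\,dx=\int_0^t\mathbb E\!\int\big(u\Delta F+b(u)F+\sigma(u)D_hF\big)\,dx\,ds.\tag{2}
$$
This is the duality definition of the Skorokhod integral, extended as in [CN, QRV].

**The entropy condition.** Call a field $V$ **regular** if $V$, $\partial_tV$ and all derivatives of order at most two in $(\nabla,D)$ lie in $L^p_T$ for every $p<\infty$. Let $\Phi$ be the flow of $\sigma$:
$$\partial_r\Phi(r,k)=\sigma(\Phi(r,k)),\qquad\Phi(0,k)=k,\qquad J:=\partial_k\Phi.$$

A **test field** is $\psi=\Phi(X,V)$, where $V$ is regular and $DV=M_aU$ for some $a>0$ and some $U$ with $|U|\in\bigcap_pL^p_T$. Its **residual** is
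$$
\begin{aligned}
\operatorname{Res}\psi={}&J\big(PV+\sigma'(\psi)D_hV\big)-\sigma(\psi)X+\sigma\sigma'(\psi)\big(|Z|_*^2-|\nabla X|^2\big)\\
&-2\sigma'(\psi)J\,\nabla X\cdot\nabla V-\Phi_{kk}|\nabla V|^2-b(\psi),
\end{aligned}\tag{3}
$$
with $J$ and $\Phi_{kk}$ evaluated at $(X,V)$. For smooth $Z$ this equals $P\psi-b(\psi)-\delta(\sigma(\psi)h)$, by (12) below. The singular terms have cancelled in (3), so it defines an integrable function whenever $|Z|_*<\infty$.

Put
$$
[w,f]=\mathbb E\!\int\big(\operatorname{sgn}(w)f+\mathbf 1_{w=0}|f|\big)\varrho\,dx=\inf_{\lambda>0}\frac{\|w+\lambda f\|_1-\|w\|_1}{\lambda}.
$$
This bracket is subadditive in $f$ and bounded by $\|f\|_1$. Its time integral is upper semicontinuous on $L^1_T\times L^1_T$.

An **entropy solution** is a solution for which there is a constant $C$ such that, for all test fields $\psi$ and all $t$,
$$
\|u(t)-\psi(t)\|_1\le\|u_0-\psi(0)\|_1+\int_0^t\Big(C\|u-\psi\|_1+[u-\psi,-\operatorname{Res}\psi]\Big)ds.\tag{4}
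$$
This is Tanaka's formula for $|u-\psi|$, taken in the mean and weakened to an inequality.

**Theorem 1.** *Let $Z$ be admissible and $u_0\in L^1$. Then (1) has a unique entropy solution $u=u[Z]$. It has the following properties.*

*(a) With $C_0=L+\sup|\Delta\varrho|/\varrho$, any two entropy solutions satisfy*
$$\|(u-\tilde u)^+(t)\|_1\le e^{C_0t}\|(u_0-\tilde u_0)^+\|_1.$$

*(b) If the $Z_j$ are admissible and $|Z_j-Z|_*\to0$, then $u[Z_j]\to u[Z]$ in $C([0,T];L^1)$. In particular, this holds for mollifications of the noise.*

*(c) Suppose $u_0$ is measurable with respect to $W(\mathcal H_1)$ for a subspace $\mathcal H_1$. Then $u(t)$ is measurable with respect to $W(\mathcal H_1)$ and the noise on $(0,t)\times\mathbb R^d$.*

*(d) If $\theta=0$ and $u_0$ is elementary, then $\sup_{t\le T}\|u(t)\|_2<\infty$.*

When $b=0$, (2) shows that $\mathbb Eu$ solves the heat equation. When $b$ and $\sigma$ are affine, testing with $e^{iW(e)}$ gives the equation that defines solutions in [LR], with an imaginary test vector.

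**Proposition 2.** *The following noises are admissible.*

*(a) For $d=0$: the derivative of fractional Brownian motion with any $H\in(0,1)$.*

*(b) For $d\ge1$: noise with covariance $\gamma_0(t-s)\gamma(x-y)$ such that*
$$\int_0^1\gamma_0(t)\,(p_t*\gamma)(0)\,dt<\infty.$$
*Here both factors are nonnegative and nonnegative definite, $\gamma$ is a tempered measure, and $\gamma_0$ is a locally integrable even function, nonincreasing on $(0,\infty)$.*

For time-independent noise ($\gamma_0=1$), the condition in (b) is Dalang's condition, which includes white noise on the line. For fractional noise with indices $H_0>1/2$ and $H_1,\dots,H_d\ge1/2$, it reads $2H_0+\sum_{i\ge1}H_i>d+1$.

**Corollary 3.** *Let $B$ be fractional Brownian motion with $H\in(0,1)$ and covariance $R_H$. For every $u_0\in L^1(\Omega)$, the equation*
$$u_t=u_0+\int_0^tb(u_s)\,ds+\int_0^t\sigma(u_s)\,\delta B_s$$
*has a unique global entropy solution. For $F=f(B_{t_1},\dots,B_{t_n})$ with $f\in C_c^\infty$,*
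$$
\mathbb E\Big[F\Big(u_t-u_0-\int_0^tb(u_s)ds\Big)\Big]=\sum_i\int_0^t\mathbb E[\sigma(u_s)\,\partial_if]\;\partial_sR_H(s,t_i)\,ds.
$$
*If $u_0$ is deterministic, then $u$ is adapted. If in addition $H\ge1/2$ and $\sigma\in C_b^2$, the integral is a classical $L^2$ Skorokhod integral, and for $H=1/2$ the solution is Itô's.*

White noise on $\mathbb R^2$ is not admissible, because $\nabla X$ is then only a distribution. Definition (2) still makes sense.

**Theorem 4.** *Let $d=2$, let $\dot W$ be time-independent white noise, and let $\sigma\in C_b^2$ and $u_0\in L^1$. There is a solution $u$ of (1) with the following property. For every sequence of Schwartz probability densities $\varphi_j\to\delta_0$, the entropy solutions driven by $\varphi_j*\dot W$ converge to $u$ in $C([0,T];L^1)$. These limits satisfy Theorem 1(a).*

In Theorem 4, uniqueness means independence of the approximation. No counterterm is added to the Wick product.

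**Proposition 5.** *Consider $\partial_tu=\cos(u)\diamond\xi$, where $\xi$ is a single standard Gaussian variable. This noise is smooth.*

*(a) For $u_0=0$ and $T>\pi/2$, no solution has $Du\in L^1_T$.*

*(b) For $u_0=\pi/2$, there is more than one solution.*

## 3. The viscous equation

Let $z$ be smooth, let $g=(P+1)z$, and let $\varepsilon\in(0,1]$. Let $b_\varepsilon$ be a mollification of $b$ with $|b_\varepsilon-b|\le L\varepsilon$. For regular $\psi$ set
$$
\operatorname{Res}_{z,\varepsilon}\psi=(P+\varepsilon N)\psi-b_\varepsilon(\psi)-\delta(\sigma(\psi)g).
$$

**Lemma 6.** *For cylindrical $v_0$ there is a regular $v$ with $\operatorname{Res}_{z,\varepsilon}v=0$ and $v(0)=v_0$. The field $v(t)$ is measurable with respect to the variables $W(e_i)$ in $v_0$ and the variables $W(g(s,\cdot))$, $0\le s\le t$.*

We call $v$ the **viscous solution** for $(z,\varepsilon,v_0)$.

*Proof.* Mehler's formula gives $\|De^{-tN}F\|_{p'}\le C_pt^{-1/2}\|F\|_{p'}$ for $1<p<\infty$. By duality, $e^{-tN}\delta$ has norm at most $C_pt^{-1/2}$ on $L^p$. This bound extends to Hilbert-valued fields. The operators $e^{t\Delta}$ and $t^{1/2}\nabla e^{t\Delta}$ are bounded on $L^p$, uniformly for $t\le T$.

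Hence Picard iteration for
$$
v(t)=e^{t(\Delta-\varepsilon N)}v_0+\int_0^te^{(t-s)(\Delta-\varepsilon N)}\big[b_\varepsilon(v)+\delta(\sigma(v)g)\big]ds
$$
converges in $C([0,T];L^p)$. It preserves the stated measurability.

Differentiate the iteration, using $De^{-tN}=e^{-t}e^{-tN}D$ and $D_e\delta(U)=\delta(D_eU)+\langle U,e\rangle$. The $L^p$ norms of the first derivatives satisfy a linear Volterra inequality with kernel $C(t-s)^{-1/2}$. So do those of the second derivatives, with a source controlled by the $L^{2p}$ norms of the lower derivatives. These norms are therefore bounded along the iteration, and the bounds pass to $v$. The equation then bounds $\partial_tv$. ∎

**Lemma 7 (Kato inequality).** *Suppose $w,\nabla w,Dw,f\in L^2_T$, the field $c$ is bounded, and $(P+\varepsilon N)w=\delta(cwg)+f$ weakly. Let $\chi(t,x)\ge0$ be smooth and deterministic, with $\chi+|\partial_t\chi|+|\nabla\chi|+|\Delta\chi|\le C\varrho$. Then*
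$$
\mathbb E\!\int\chi w^+dx\,\Big|_0^t\le\int_0^t\mathbb E\!\int\big(w^+(\partial_s+\Delta)\chi+\chi\mathbf 1_{w>0}f\big)\,dx\,ds.
$$

*Proof.* The field $w$ is a variational solution in the normal triple built on $\{w:w,\nabla w,Dw\in L^2\}\subset L^2$. Test the equation with $\chi s_\eta(w)$, where $s_\eta(w)=\min(1,w^+/\eta)$.

The term $-\chi s_\eta'(w)(|\nabla w|^2+\varepsilon|Dw|^2)$ is nonpositive. The Skorokhod term contributes $\chi c\,w\,s_\eta'(w)D_gw$. This is bounded by $C\varrho\mathbf 1_{0<w<\eta}|Dw|$, so its integral tends to zero. Let $\eta\downarrow0$. ∎

Let $v$ be a viscous solution and $\psi$ a regular field. Since $\sigma(v)-\sigma(\psi)=c\,(v-\psi)$ with $|c|\le L$, Lemma 7 applies to $\pm(v-\psi)$ with $\chi=\varrho$. It gives
$$
\|v(t)-\psi(t)\|_1\le\|v_0-\psi(0)\|_1+\int_0^t\Big(C_0\|v-\psi\|_1+[v-\psi,-\operatorname{Res}_{z,\varepsilon}\psi]\Big)ds.\tag{5}
$$
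For two viscous solutions with the same $z$ and $\varepsilon$, it gives
$$
\|(v-\tilde v)^+(t)\|_1\le e^{C_0t}\|(v_0-\tilde v_0)^+\|_1.\tag{6}
$$

## 4. The trace estimate

Define $\beta$ by $\beta''(k)=\langle k\rangle^{-\theta}$ and $\beta(0)=\beta'(0)=0$. Then $k\beta'(k)\le2\beta(k)$ and $|k|\log\langle k\rangle\le C(1+\beta(k))$. For a viscous solution $v$, put
$$
m=\beta''(v)\big(|\nabla v|^2+\varepsilon|Dv|^2\big),\qquad G=\langle v\rangle+|D_gv|+m.
$$
Note that $|\nabla v|\le G$ and $\sqrt\varepsilon\,|Dv|\le G$.

**Lemma 8.** *Assume that $\nu_z\le\nu_0$, where $\nu_0(\lambda)\to0$, and that $|v_0|+|D_{g(q)}v_0|\le c_0$ for all $q$. The following bounds hold with $C$ depending only on $\nu_0,c_0,T,d$ and the coefficients.*

*(i) If $|z|_*\le c_0$, then $\sup_t\|\beta(v(t))\|_1+\|G\|_{1,T}\le C$.*

*(ii) If $\theta=0$, then $\|G\|_{1,T}+\sup_q\|D_{\tau_qg}v\|_{1,T}\le C(1+\sup|K_z|)$.*

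*Proof.* Let $y(t)=1+\|\beta(v(t))\|_1$ and $\alpha_q(t)=\|D_{\tau_qg}v(t)\|_1$.

*Step 1: energy.* Test the equation with $\varrho\beta'(v)$. We have $\mathbb E[\beta'(v)\delta(\sigma(v)g)]=\mathbb E[\beta''(v)\sigma(v)D_gv]$ and $|\beta''\sigma|\le L$. Therefore
$$
y'+\|m\|_1\le Cy+L\alpha_0.\tag{7}
$$

*Step 2: the linearized equation.* Let $\mathcal Lw=(P+\varepsilon N)w-\delta(\sigma'(v)wg)$. For fixed $e\in\mathcal H$, differentiation of the equation and the chain rule give
$$
\mathcal LD_ev=(b_\varepsilon'(v)-\varepsilon)D_ev+\sigma(v)\langle g,e\rangle,
$$
$$
\mathcal L\sigma(v)=\sigma'(v)b_\varepsilon(v)+\sigma\sigma''(v)D_gv-\sigma''(v)\big(|\nabla v|^2+\varepsilon|Dv|^2\big).
$$
In particular, $|\mathcal L\sigma(v)|\le CG$.

We remove the singular source $\sigma(v)\langle g,e\rangle$ by putting
$$\ell=\langle z,e\rangle,\qquad w=D_ev-\sigma(v)\ell.$$
Since $P\ell=\langle g,e\rangle-\ell$,
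$$
\mathcal Lw=(b_\varepsilon'(v)-\varepsilon)w+\ell\big[(b'_\varepsilon(v)-\varepsilon+1)\sigma(v)-\mathcal L\sigma(v)\big]+2\sigma'(v)\nabla v\cdot\nabla\ell.
$$
Hence $|\mathcal Lw|\le C|w|+C(|\ell|+|\nabla\ell|)G$.

Apply Lemma 7 to $\pm w$ with $\chi(s)=e^{C(t-s)}e^{(t-s)\Delta}\chi_0$, where $0\le\chi_0\in C_c^\infty$. For almost every $(t,x)$ this yields
$$
\mathbb E|w(t,x)|\le C\,p_t*\mathbb E|w(0)|\,(x)+C\int_0^tp_{t-s}*\big[(|\ell|+|\nabla\ell|)\,\mathbb EG\big](s,x)\,ds.
$$
Both sides are continuous in $e$ and $\mathcal H$ is separable. So the exceptional set can be chosen independently of $e$.

We may therefore take $e=g((t,x)+q)$, for which $\ell(s,x')=K_z((t-s,x-x')+q)$. Integrating against $\varrho(x)\,dx$ gives
$$
\alpha_q(t)\le|K_z(q)|\,\|\sigma(v(t))\|_1+C+Ck_q(t)+C\int_0^tk_q(t-s)\|G(s)\|_1\,ds,\tag{8}
$$
where
$$k_q(t)=\int e^{|x|}p_t(x)\,(|K_z|+|\nabla K_z|)((t,x)+q)\,dx.$$

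*Step 3: closing the estimate.* Write $I(f)=\int_0^Te^{-\lambda t}f(t)\,dt$, so that $I(k_q)\le\nu_0(\lambda)$. All quantities below are finite because $v$ is regular. For large $\lambda$, (7) gives
$$\lambda I(y)+I(\|m\|_1)\le C(1+I(\alpha_0)),$$
and hence $I(\|G\|_1)\le C(1+I(\alpha_0))$. Inserting this in (8) with $q=0$, we obtain
$$
I(\alpha_0)\le|z|_*^2\,I(\|\sigma(v)\|_1)+C+C\nu_0(\lambda)(1+I(\alpha_0)),
$$
with $C$ independent of $\lambda$.

In case (i), the first term on the right is at most $C\lambda^{-1}(1+I(\alpha_0))$. In case (ii), it is at most $C\sup|K_z|$. Fix $\lambda$ large enough to absorb $I(\alpha_0)$. The remaining bounds follow from (7) and (8). ∎

## 5. Test fields that almost solve the equation

The flow satisfies $\sigma(\Phi)=J\sigma(k)$, $J=\exp\int_0^r\sigma'(\Phi)$ and $e^{-C|r|}\le\langle\Phi\rangle/\langle k\rangle\le e^{C|r|}$. Also, $\sigma\sigma''$ is bounded. It follows that
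$$
\frac{|\Phi-k|}{\langle k\rangle^\theta}+|J-1|+|\sigma'(\Phi)-\sigma'(k)|\le C|r|e^{C|r|}.\tag{9}
$$
Differentiating $J$ gives
$$
\Phi_{kk}=J\int_0^r\sigma''(\Phi(r',k))\,J(r',k)\,dr',\tag{10}
$$
and so
$$
|\Phi_{kk}|\le C|r|e^{C|r|}\beta''(k).\tag{11}
$$

Let $\psi=\Phi(R,V)$, where $V$ is regular and $R$ is a smooth stationary Gaussian field. Then $\psi$ is regular. For smooth $h$, the chain rule gives
$$
\begin{aligned}
P\psi-\delta(\sigma(\psi)h)={}&\sigma(\psi)\big(PR-W(h)\big)+J\big(PV+\sigma'(\psi)D_hV\big)\\
&+\sigma\sigma'(\psi)\big(D_hR-|\nabla R|^2\big)-2\sigma'(\psi)J\,\nabla R\cdot\nabla V-\Phi_{kk}|\nabla V|^2.
\end{aligned}\tag{12}
$$

We now adjoin an independent copy $W'$ of $W$, and allow $V$ to be a regular field of $(W,W')$. The residual is defined with $W'$ frozen, while norms and brackets include the expectation over $W'$. By Fubini's theorem, (4) and (5) remain valid for such fields.

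**Lemma 9.** *Let the $Z_j$ be smooth with $|Z_j-Z|_*\to0$, and let $\varepsilon_j\to0$. For a test field $\psi=\Phi(X,V)$, put $X_j=W(Z_j)$ and $\psi_j=\Phi(X_j,V)$. Then $\psi_j\to\psi$ in $C([0,T];L^1)$ and $\operatorname{Res}_{Z_j,\varepsilon_j}\psi_j\to\operatorname{Res}\psi$ in $L^1_T$.*

*Proof.* The first claim follows from (9) and the flow property. For the second, let $h_j=(P+1)Z_j$ and apply (12) with $R=X_j$. We have $PX_j-W(h_j)=-X_j$ and $D_{h_j}X_j=|Z_j|_*^2$.

Moreover $(X_j,\nabla X_j)\to(X,\nabla X)$ in every $L^p_T$, with bounded exponential moments, and $M_ah_j\to M_ah$ uniformly. Each term therefore converges in measure to the corresponding term of (3), and is bounded in $L^2_T$. Finally, $N\psi_j$ is bounded in $L^2_T$, so $\varepsilon_jN\psi_j\to0$. ∎

**Proposition 10.** *Let $Z$ be admissible, $v_0$ elementary and $\eta>0$. There are a test field $\psi$ and a field $\mathcal D\in L^1_T$, both depending on $(W,W')$, such that*
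$$
\|\psi(0)-v_0\|_1+\|\operatorname{Res}\psi+\mathcal D\|_{1,T}\le\eta,
$$
*and such that $[w-\psi,\mathcal D]\le0$ for almost every $t$, for every field $w$ that does not depend on $W'$. If $\theta=0$, then $\sup_t\|\psi(t)\|_2$ is bounded independently of $\eta$.*

*Proof. Step 1: the coupling.* For $a>0$, let $A=e^{-a}M_a$ and $S=(1-A^2)^{1/2}$. The operator $S$ has a bounded inverse and commutes with $\tau$. The processes
$$
W^\flat(e)=W(Ae)+W'(Se),\qquad W^\sharp(e)=W(Se)-W'(Ae)
$$
are independent and isonormal. Put
$$z=AZ,\qquad g=(P+1)z,\qquad\zeta=SZ,\qquad R=W^\sharp(\zeta).$$
Then $X=W^\flat(z)+R$, and $|\zeta|_*^2=|Z|_*^2-|z|_*^2\to0$ as $a\to0$.

Since $K_z=e^{-2a}\rho_{2a}*K_Z$, we have $\nu_z\le\nu_Z$. Since $v_0$ is elementary, $D_{g(q)}v_0$ is bounded uniformly in $a$ and $q$. Thus Lemma 8(i) applies to the viscous solution for $(z,\varepsilon,v_0)$, uniformly in $a$ and $\varepsilon$.

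From now on, $v$, $Dv$, $Nv$ and $G$ denote this solution and the associated fields **evaluated at $W^\flat$**. They are independent of $R$. Define
$$
\psi=\Phi(R,v)=\Phi(X,V),\qquad V=\Phi(-W^\flat(z),v).
$$
The field $V$ is a regular function of $W^\flat$, so its derivative in $W$ carries the factor $A$. Hence $\psi$ is a test field.

As $a\to0$, the field $\psi(0)$ converges in $L^1$ to $v_0$ evaluated at $W$. If $\theta=0$, then $\beta(k)=k^2/2$ and $|\psi|\le|v|+L|R|$, which gives the $L^2$ bound.

*Step 2: the residual.* In the notation of Lemma 9, $\psi_j=\Phi(R_j,v)$ with $R_j=X_j-W^\flat(z)$. Apply (12) to this representation. We have $PR_j-W(h_j)=-R_j-W^\flat(g)$. The $W$-derivatives of $R_j$ and of $v$ in the direction $h_j$ are, respectively,
$$|Z_j|_*^2-\langle z,Ah_j\rangle\to|\zeta|_*^2,\qquad\langle Dv,Ah_j\rangle\to D_gv.$$
Substitute the equation
$$Pv=-\varepsilon Nv+b_\varepsilon(v)+\sigma(v)W^\flat(g)-\sigma'(v)D_gv.$$
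The terms containing $W^\flat(g)$ cancel, because $J\sigma(v)=\sigma(\psi)$. Let $\delta^\flat,\delta^\sharp,\delta'$ be the divergences for $W^\flat,W^\sharp,W'$. Then $\delta^\flat(JDv)=JNv-\Phi_{kk}|Dv|^2$. Letting $j\to\infty$, we obtain
$$
\operatorname{Res}\psi=\mathcal E-\varepsilon\,\delta^\flat(JDv),
$$
where $J$ and $\Phi_{kk}$ are now evaluated at $(R,v)$, and
$$
\begin{aligned}
\mathcal E={}&-\sigma(\psi)R+J\big(\sigma'(\psi)-\sigma'(v)\big)D_gv+\sigma\sigma'(\psi)\big(|\zeta|_*^2-|\nabla R|^2\big)\\
&-2\sigma'(\psi)J\,\nabla R\cdot\nabla v-\Phi_{kk}\big(|\nabla v|^2+\varepsilon|Dv|^2\big)+Jb_\varepsilon(v)-b(\psi).
\end{aligned}\tag{13}
$$
By (9) and (11),
$$
|\mathcal E|\le Ce^{C|R|}\big(|R|+|\nabla R|+|\nabla R|^2+|\zeta|_*^2+\varepsilon\big)\,G.
$$
Since $R$ and $G$ are independent, Lemma 8(i) gives $\|\mathcal E\|_{1,T}\le C(|\zeta|_*+\varepsilon)$.

*Step 3: the viscous term.* The derivative of $\psi$ in $W'$ is $D'\psi=JS(Dv-\sigma(v)z)$. Put
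$$U=S^{-2}D'\psi,\qquad\mathcal D=\varepsilon\,\delta'(U).$$
Since $W'(e)=W^\flat(Se)-W^\sharp(Ae)$, we have $\delta'(U)=\delta^\flat(SU)-\delta^\sharp(AU)$. Let $\Xi=AS^{-1}(Dv-\sigma(v)z)$, which depends only on $W^\flat$. Then
$$
\begin{aligned}
\delta^\flat(JDv)-\delta'(U)&=\delta^\flat(\sigma(\psi)z)+\delta^\sharp(J\Xi)\\
&=J\big(\sigma(v)W^\flat(z)-\sigma'(\psi)D_zv+W^\sharp(\Xi)-\sigma'(\psi)\langle\zeta,\Xi\rangle\big).
\end{aligned}
$$
Integrate first over $W^\sharp$. Then use $|Dv|\le\varepsilon^{-1/2}G$ and
$$|v|\,|W^\flat(z)|\le|v|\log(1+|v|)+e^{|W^\flat(z)|}.$$
By Lemma 8(i), the $L^1_T$ norm of $\delta^\flat(JDv)-\delta'(U)$ is at most $C_a\varepsilon^{-1/2}$. Therefore
$$
\|\operatorname{Res}\psi+\mathcal D\|_{1,T}\le C(|\zeta|_*+\varepsilon)+C_a\sqrt\varepsilon.
$$
Choose $a$ small, and then $\varepsilon$ small.

*Step 4: the sign.* Freeze $(t,x,W)$. Then $w$ is a constant, and $\psi\in\mathbb D^{2,2}$ as a function of $W'$. For $s_n(k)=\tanh(nk)$,
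$$
\mathbb E'\big[s_n(w-\psi)\,\delta'(U)\big]=-\mathbb E'\big[s_n'(w-\psi)\,|S^{-1}D'\psi|^2\big]\le0.
$$
Let $n\to\infty$. On the set $\{\psi=w\}$ we have $D'\psi=0$, and hence $\delta'(U)=0$, by locality of the derivative and the divergence [Nu, §1.3.5]. Thus $[w-\psi,\mathcal D]\le0$. ∎

## 6. Proof of Theorem 1

Fix an elementary $v_0$ and $\eta>0$, and take $\psi$ and $\mathcal D$ from Proposition 10.

**Uniqueness.** If $u$ is an entropy solution, then
$$[u-\psi,-\operatorname{Res}\psi]\le[u-\psi,\mathcal D]+\|\operatorname{Res}\psi+\mathcal D\|_1\le\|\operatorname{Res}\psi+\mathcal D\|_1.$$
By (4) and Gronwall's lemma,
$$
\sup_t\|u(t)-\psi(t)\|_1\le e^{CT}\big(\|u_0-v_0\|_1+\eta\big).\tag{14}
$$
The same $\psi$ serves for every entropy solution with datum $u_0$, and the right side can be made arbitrarily small. This proves uniqueness.

**Existence.** Choose any smooth $Z_j$ with $|Z_j-Z|_*\to0$, any $\varepsilon_j\to0$, and any cylindrical $u_{0,j}\to u_0$ in $L^1$. Let $u_j$ be the corresponding viscous solutions. Apply (5) to $u_j$ and the field $\psi_j$ of Lemma 9.

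The flow is increasing in $k$. Hence $u_j-\psi_j$ has the same sign as $\Phi(X-X_j,u_j)-\psi$. The field $\Phi(X-X_j,u_j)$ does not depend on $W'$, so $[u_j-\psi_j,\mathcal D]\le0$. By Lemma 9 and Gronwall's lemma,
$$
\limsup_j\,\sup_t\|u_j(t)-\psi(t)\|_1\le e^{C_0T}\big(\|u_0-v_0\|_1+\eta\big).
$$
Thus $(u_j)$ is Cauchy in $C([0,T];L^1)$. Let $u$ be its limit.

For elementary $F$, the field $NF$ is bounded with compact support in $x$, and $D_{h_j}F\to D_hF$ uniformly. So (2) follows from the viscous equations. For every test field, (4) follows from (5), Lemma 9 and upper semicontinuity of the bracket.

**Properties.** Part (a) follows from (6).

For (b), the existence proof shows that $u[Z_j]$ is within $1/j$ of a viscous solution whose data are within $1/j$ of $(Z_j,0,u_0)$. The same proof shows that these viscous solutions converge to $u[Z]$.

For (c), choose the $u_{0,j}$ with directions in $\mathcal H_1$, and use mollifiers that sample only the preceding time interval of length $1/j$. Fix $0<s<t$. For $j>1/s$, let $\tilde u_j$ solve the viscous equation started at time $s$ from $u_{0,j}$. By Lemma 6, $\tilde u_j(t)$ has the required measurability. By (6),
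$$\|u_j(t)-\tilde u_j(t)\|_1\le C\|u_j(s)-u_{0,j}\|_1.$$
Let $j\to\infty$ and then $s\to0$.

For (d), take $v_0=u_0$ in (14), let $\eta\to0$, and apply Fatou's lemma. ∎

## 7. Admissible noises

**Proof of Proposition 2.** (a) Take $B$ two-sided, let $\tau$ shift its increments, and set
$$X(t)=\int_0^\infty e^{-r}(B_t-B_{t-r})\,dr.$$
Then $(\partial_t+1)X=\dot B$. With $\mathsf v(t)=|t|^{2H}$,
$$
K_Z(t)=\tfrac12\int_0^\infty e^{-r}\big(\mathsf v'(t+r)-\mathsf v'(t)\big)\,dr.
$$
The function $\mathsf v'$ is the sum of an integrable function and a Lipschitz function. Hence $K_Z\in L^1(\mathbb R)+L^\infty(\mathbb R)$, which implies $\nu_Z(\lambda)\to0$.

(b) The function $\bar\gamma(r)=(p_r*\gamma)(0)=\sup_x(p_r*\gamma)(x)$ is nonincreasing. By Parseval's identity,
$$
|Z|_*^2=\int_0^\infty e^{-r}\gamma_0(r)\bar\gamma(r)\,dr<\infty.
$$
Moreover,
$$
K_Z(t,x)=\int_0^\infty e^{-r}\gamma_0(t+r)\,(p_r*\gamma)(x)\,dr.
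$$
Use $p_r+|\nabla p_r|\le C(1+r^{-1/2})p_{2r}$, and $e^{|x|}p_t\le Cp_{2t}$ for $t\le T$. For $\lambda\ge2$,
$$
\begin{aligned}
\nu_Z(\lambda)&\le C\sup_s\int_0^\infty\!\!\int_0^\infty e^{-\lambda t-r}(1+r^{-1/2})\,\gamma_0(s+t+r)\,\bar\gamma(t+r)\,dr\,dt\\
&\le C\lambda^{-1/2}\sup_s\int_0^\infty e^{-l}\,\bar\gamma(l)\,\gamma_0(s+l)\,dl\\
&\le C\lambda^{-1/2}|Z|_*^2.
\end{aligned}
$$
The last step is the Hardy–Littlewood rearrangement inequality. ∎

**Proof of Corollary 3.** Write $B_{t_i}=W(e_i)$ and use (2) with the directions $M_ae_i$. As $a\to0$, we have $W(M_ae_i)\to B_{t_i}$ in probability, and
$$\langle h,M_ae_i\rangle=\rho_a*\partial_sR_H(\cdot,t_i)\to\partial_sR_H(\cdot,t_i)\quad\text{in }L^1(0,T).$$
This proves the duality formula. Adaptedness is Theorem 1(c).

If $H\ge1/2$ and $\sigma\in C_b^2$, then $\sigma(u)\mathbf 1_{[0,t]}$ is a bounded $\mathcal H$-valued random variable. For deterministic $u_0$, Theorem 1(d) gives $u_t-u_0-\int_0^tb(u_s)ds\in L^2$. Elementary variables are dense in $\mathbb D^{1,2}$, so (2) identifies this variable with $\delta(\sigma(u)\mathbf 1_{[0,t]})$. For $H=1/2$, the Skorokhod integral of an adapted integrand is its Itô integral. ∎

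## 8. Planar white noise: proof of Theorem 4

Here $\mathcal H=L^2(\mathbb R^2)$, the group acts by spatial translations, $Z=(1-\Delta)^{-1}\delta_0$, and $\theta=0$. For a probability measure $\varphi$, put $Z^\varphi=\varphi*Z$. Let $\Pi_n$ be the Fourier projection onto $[-2^n,2^n]^2$.

The constant in Theorem 1(a) does not depend on the noise. By density, we may therefore assume that $u_0$ is elementary, with directions of compact Fourier support. We claim that, for large $n$ and uniformly in $\varphi$,
$$
\sup_t\big\|u[\Pi_{n+1}Z^\varphi](t)-u[\Pi_nZ^\varphi](t)\big\|_1\le Cn2^{-n/3}.\tag{15}
$$

This implies the theorem. Taking $\varphi=\delta_0$ shows that $u[\Pi_nZ]$ converges to some $u$. By (15) and Theorem 1(b), $u[Z^{\varphi_j}]$ is within $Cn2^{-n/3}$ of $u[\Pi_nZ^{\varphi_j}]$. By Theorem 1(b) again, the latter converges to $u[\Pi_nZ]$ as $j\to\infty$. Hence $u[Z^{\varphi_j}]\to u$. Both (2) and Theorem 1(a) pass to the limit.

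It remains to prove (15).

**Step 1: reduction to one oscillating term.** Put
$$\Lambda=2^n,\qquad z=\Pi_nZ^\varphi,\qquad\zeta=(\Pi_{n+1}-\Pi_n)Z^\varphi,\qquad R=W(\zeta),$$
and let $g=(1-\Delta)z$ and $f=(1-\Delta)\zeta$. Plancherel's theorem gives
$$
|\zeta|\le C\Lambda^{-1},\qquad|\nabla\zeta|\le C,\qquad|\Delta\zeta|+|f|+|g|\le C\Lambda,\qquad\sup|K_z|\le Cn.
$$
We have $K_z=\Pi_n(\varphi*\check\varphi*Z)$, where $\check\varphi$ is the reflection of $\varphi$. Also $Z\in W^{1,3/2}(\mathbb R^2)$. By M. Riesz's theorem, the $\Pi_n$ are uniformly bounded on $L^{3/2}(\mathbb R^2)$. Since $\|e^{|x|}p_t\|_{L^3(\mathbb R^2)}\le Ct^{-2/3}$, we get $\nu_z(\lambda)\le C\lambda^{-1/3}$.

Let $v$ and $\hat v$ be the viscous solutions for $(z,\varepsilon,u_0)$ and $(z+\zeta,\varepsilon,u_0)$. Lemma 8(ii) gives
$$
\|G\|_{1,T}+\|\nabla v\|_{2,T}^2+\sup_q\|D_{\tau_qg}v\|_{1,T}\le Cn.\tag{16}
$$
For large $n$, the field $v$ is measurable with respect to the $\sigma$-field $\mathcal G$ generated by $W(\Pi_n\mathcal H)$. The field $R$ is independent of $\mathcal G$.

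Let $\psi=\Phi(R,v)$. Use (12) and $N\psi=\delta(JDv)+\delta(\sigma(\psi)\zeta)$ to get
$$
\operatorname{Res}_{z+\zeta,\varepsilon}\psi=\mathcal E+\varepsilon\big(\sigma(\psi)R-\sigma\sigma'(\psi)|\zeta|^2\big),
$$
where $\mathcal E$ is (13) with $b_\varepsilon(\psi)$ in place of $b(\psi)$. Put $Q=\mathbb E|\nabla R|^2-|\nabla R|^2$ and
$$
\Theta=\sigma\sigma'(v)\,Q-2\nabla R\cdot\nabla\sigma(v).\tag{17}
$$
Equivalently,
$$
\Theta=\sigma\sigma'(v)\,Q+2\sigma(v)\Delta R-2\nabla\cdot(\sigma(v)\nabla R).\tag{18}
$$
By (9) and (11),
$$|\operatorname{Res}_{z+\zeta,\varepsilon}\psi-\Theta|\le Ce^{C|R|}(|R|+|\zeta|^2)(1+|\nabla R|^2)\,G.$$
By independence and (16), the right side has $L^1_T$ norm at most $Cn/\Lambda$.

**Step 2: a corrector.** Put $\lambda=\Lambda^{4/3}$ and
$$
Y(t)=-\int_0^te^{-\lambda s}e^{s\Delta}e^{-\varepsilon sN}\Theta(t-s)\,ds.
$$
The field $Y$ is regular, by the smoothing estimates used in Lemma 6, because $\Theta,\nabla\Theta,D\Theta$ lie in every $L^p_T$. It satisfies $(P+\varepsilon N)Y=-\Theta-\lambda Y$. Expanding $\delta\big((\sigma(\psi+Y)-\sigma(\psi))(g+f)\big)$, we find
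$$
\begin{aligned}
|\operatorname{Res}_{z+\zeta,\varepsilon}(\psi+Y)|\le{}&|\operatorname{Res}_{z+\zeta,\varepsilon}\psi-\Theta|+C|Y|\big(\lambda+|W(g+f)|\big)\\
&+C|Y|\,|D_{g+f}\psi|+C|D_{g+f}Y|.
\end{aligned}\tag{19}
$$

We bound the last three terms. Each product in (17) and (18) consists of a $\mathcal G$-measurable factor and an independent factor in the first or second chaos. The operator $e^{-\varepsilon sN}$ acts on the former as a Markov operator, and multiplies the latter by a number in $(0,1]$.

*The term $|Y|(\lambda+|W(g+f)|)$.* The spectral density of $\nabla R$ is at most $C\Lambda^{-2}$ and is supported on a set of area $C\Lambda^2$. So the covariance of $\nabla R$ has squared $L^2(\mathbb R^2)$ norm at most $C\Lambda^{-2}$. By Plancherel's theorem and Wick's formula, for deterministic $F$,
$$
\mathbb E\Big|\int F\,\nabla R\,dx\Big|^2+\mathbb E\Big|\int FQ\,dx\Big|^2\le C\Lambda^{-2}\int F^2dx.
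$$
Apply this conditionally on $\mathcal G$, using (17) and $p_s^2\le Cs^{-1}p_s$. We obtain
$$
\|Y(t)\|_2\le C\Lambda^{-1}\int_0^te^{-\lambda s}s^{-1/2}\big(1+\|\nabla v(t-s)\|_2\big)\,ds.
$$
By (16), $\|Y\|_{2,T}\le C\sqrt n\,\Lambda^{-1}\lambda^{-1/2}$. The $L^1_T$ norm of this term is therefore at most
$$C(\lambda+\Lambda)\|Y\|_{2,T}\le C\sqrt n\,\Lambda^{-1/3}.$$

*The term $|Y|\,|D_{g+f}\psi|$.* The $\mathcal G$-measurable factors in (18) are bounded, so
$$
\mathbb E\big[Y^2\mid\mathcal G\big]^{1/2}\le C\int_0^\infty e^{-\lambda s}(\Lambda+s^{-1/2})\,ds\le C\Lambda^{-1/3}.\tag{20}
$$
Also $D_{g+f}\psi=\sigma(\psi)|\zeta|_*^2+JD_gv$. The conditional Cauchy–Schwarz inequality and (16) bound the $L^1_T$ norm of this term by $Cn\Lambda^{-1/3}$.

*The term $|D_{g+f}Y|$.* The derivative $D_{g(x)}$ acts only on the $\mathcal G$-measurable factors. At the integration point $x'$ it produces $D_{g(x)}v(\cdot,x')$, which is controlled by the last term in (16). Using (18) and the integral in (20), we get $\|D_gY\|_{1,T}\le Cn\Lambda^{-1/3}$.

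The derivative $D_{f(x)}$ acts only on the factors built from $R$, and $|D_{f(x)}\nabla R(x')|\le C\Lambda$. Using (17),
$$\|D_fY\|_{1,T}\le C\Lambda\lambda^{-1}(1+\|\nabla v\|_{1,T})\le Cn\Lambda^{-1/3}.$$

**Step 3: conclusion.** By (19), the residual of $\psi+Y$ has $L^1_T$ norm at most $Cn\Lambda^{-1/3}$. By (20) and $|\psi-v|\le L|R|$, we also have $\sup_t\|\psi+Y-v\|_1\le C\Lambda^{-1/3}$.

Apply (5) to $\hat v$ and $\psi+Y$. This gives $\sup_t\|\hat v-v\|_1\le Cn\Lambda^{-1/3}$, uniformly in $\varepsilon$. By Section 6, the viscous solutions converge to the entropy solutions as $\varepsilon\to0$. This proves (15). ∎

## 9. Proof of Proposition 5

Here $\mathcal H=\mathbb R$, the group is trivial and $Z=h=1$. Equation (2) says that $u(t,\xi)$ is a distributional solution of
$$
\partial_tu+\partial_\xi\cos u=\xi\cos u.
$$

(a) Suppose $Du\in L^1_T$. Then $u\in W^{1,1}_{\rm loc}$ in $(t,\xi)$, by the equation. By the chain rule, $\chi=\mathbf 1_{k<u(t,\xi)}$ solves
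$$\partial_t\chi-\sin k\;\partial_\xi\chi+\xi\cos k\;\partial_k\chi=0.$$
The vector field $(-\sin k,\ \xi\cos k)$ is smooth and complete. Hence $\{k<u(t,\xi)\}$ is, up to a null set, the image of $\{k<0\}$ under its flow.

This flow fixes the origin, and its derivative there is the rotation by the angle $t$. Take $\pi/2<t<\min(\pi,T)$ and a small $\kappa>0$. Then $\chi(t)=1$ near $(0,\kappa)$ and $\chi(t)=0$ near $(0,-\kappa)$. This is impossible, because $\chi$ is nonincreasing in $k$.

(b) The constant $\pi/2$ is a solution. To construct another, let $U$ be the smooth solution near $(t,\xi)=(0,0)$ with $U(0,\cdot)=0$, given by characteristics. Define curves starting at $0$ by
$$
\xi_1'=\frac{\cos U}{U-\pi/2}(t,\xi_1),\qquad\xi_2'=\frac{\cos U}{U-3\pi/2}(t,\xi_2).
$$
Their initial slopes are $-2/\pi$ and $-2/(3\pi)$. So $\xi_1<\xi_2<0$ on some interval $(0,t_0]$.

Put $u=U$ on $(\xi_1,\xi_2)$, $u=3\pi/2$ on $(\xi_2,0)$, and $u=\pi/2$ elsewhere. The Rankine–Hugoniot condition holds on all three curves. Hence $u$ is a nonconstant solution on $[0,t_0]$ with $u_0=\pi/2$. Theorem 1 continues it to $[0,T]$. ∎
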